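\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}\newcommand{\cF}{\mathcal F}\newcommand{\cc}{\mathfrak c}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\PGL}{PGL}\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\sw}{sw}\DeclareMathOperator{\CT}{CT}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\tr}{tr}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}
\title{The Kuznetsov trace formula on $\GL(n)$ with prescribed local ramifications}
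\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Kuznetsov trace formula on $\GL(n)$ whose spectral side contains exactly the representations with prescribed inertial types at finitely many primes. The rank, the primes, the types and the central character are arbitrary. The main term is the square root of the adjoint conductor. The generalized Kloosterman sums are given by a recursion in Rankin--Selberg gamma factors, and their outer moduli are divisible by an explicit integer. For supercuspidal types we bound all the moduli, and show that the bound for the outer ones is attained. As applications we obtain a large sieve inequality and Sarnak's density exponent for each of these families.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
The Petersson and Kuznetsov formulae turn averages of Fourier coefficients into sums of Kloosterman sums. The forms of a given powerful level fall into much smaller families according to their local components, and one would like a formula for each family. Such formulae are known for $\PGL_2$. Here we prove one for $\GL_n$ and every inertial type.

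\subsection{The known trace formulae}
Hu \cite{Hu} treated newforms with trivial central character and level $p^\cc$, where $p$ is odd and $\cc\ge3$. The component at $p$ runs over a small family of supercuspidal or principal series representations. His main term has size about $p^{\cc/2}$, and the moduli of his generalized Kloosterman sums are divisible by an integer of about the same size. He suggested that his test functions would also be useful in higher rank.

Hu, Petrow and Young \cite{HPY} shrank the families, included the dihedral representations at $p=2$, and proved a large sieve inequality. Di Scipio added weight two and opposite signs \cite{DS1}. In \cite{DS2} he isolated a single supercuspidal representation at any prime, and wrote the geometric side in terms of $p$-adic Bessel functions. All of this concerns $\PGL_2$.

In higher rank, the Kuznetsov formula has given density theorems for congruence subgroups \cite{Bl,AB,As,ABN}, and Jana \cite{Ja} used a fixed supercuspidal component to remove the continuous spectrum. We know of no earlier formula for $n\ge3$ that isolates an arbitrary, varying inertial type.

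\subsection{Main results}
Let $n\geq2$, and let $F$ be a $p$-adic field with residue cardinality $q$. Fix an $n$-dimensional representation
\[
\rho=\bigoplus_i\rho_i^{\oplus e_i}
\]
of the Weil group $W_F$. The $\rho_i$ are irreducible and unitary of dimension $n_i$, and no two are unramified twists of each other. Let $t_i$ be the number of unramified characters fixing $\rho_i$. We write $\cc(\cdot)$ and $\sw(\cdot)$ for Artin and Swan exponents.

For an irreducible generic representation $\pi$ of $\GL_n(F)$, let $\rho_\pi$ be its Langlands parameter with the monodromy forgotten. Let $\Omega$ be the set of $\pi$ for which $\rho_\pi$ and $\rho$ agree on inertia. We consider two local families $\Omega^\eta$, $\eta\in\{0,1\}$, with weights $h^\eta$:
\begin{align*}
\Omega^0&=\{\pi\in\Omega\text{ with trivial monodromy}\},&\rho^0&=\rho,&h^0(\pi)&=L(1,\rho_\pi\otimes\rho_\pi^\vee)^{-1},\\
\Omega^1&=\Omega,&\rho^1&=\textstyle\bigoplus_i\rho_i\otimes\mathrm{Sp}(e_i),&h^1(\pi)&=\textstyle\prod_i\prod_{b=1}^{e_i}(1-q^{-bt_i}).
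\end{align*}
Both weights are extended by zero outside $\Omega$. On unitary generic representations, $h^\eta$ is positive on $\Omega^\eta$ and zero elsewhere. Every generic representation lies in some $\Omega^1$. Put
\begin{equation}\label{eq:Ck}
C=q^{\cc(\rho^\eta\otimes\rho^{\eta\vee})/2},\qquad
k=\min_i\left\lfloor\frac{\cc(\rho_i\otimes\rho^{\eta\vee})}{n_i}\right\rfloor .
\end{equation}

\subsubsection{The refined Kuznetsov trace formula}
Choose data $(\rho_p,\eta_p)$ for $p$ in a finite set $S$ of primes. Let $\cF$ be the set of cuspidal representations $\pi$ of $\GL_n(\A_\Q)/\R_{>0}$ that are unramified outside $S$ and have $\pi_p\in\Omega_p^{\eta_p}$ for $p\in S$. Put
\[
C_\cF=\prod_{p\in S}C_p,\qquad c_0=\prod_{p\in S}p^{k_p},\qquad \varepsilon=\prod_{p\in S}\det\rho_p(-1),\qquad
w_\pi=\frac{\prod_{p\in S}h_p^{\eta_p}(\pi_p)}{\operatorname{Res}_{s=1}L^S(s,\pi\times\tilde\pi)}.
\]
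If every $\eta_p$ is $0$, then $w_\pi=1/L(1,\pi,\Ad)$.

For $M=(m_1,\dots,m_{n-1})$ let $d_M=\diag(m_1\cdots m_{n-1},\dots,m_{n-1},1)$. Let $A_\pi(M)$ be the normalized Fourier coefficient, so that $A_\pi(m,1,\dots,1)=\lambda_\pi(m)$. A matrix is \emph{relevant} if it is block antidiagonal with scalar blocks. Its lower left $j\times j$ minor is denoted by $\Delta_j$. The Bessel distributions $J_\pi$ and the orbital integrals $I_\gamma$ are recalled in Section~\ref{sec:not}.

\begin{theo}\label{thm:main}
Let $f_\infty\in C_c^\infty(\GL_n(\R)/\R_{>0})$, and let $M,M'\in\mathbb N^{n-1}$ have entries prime to $S$. Then
\[
\sum_{\pi\in\cF}w_\pi A_\pi(M)\overline{A_\pi(M')}J_{\pi_\infty}(f_\infty)+\mathrm{Eis}
=\delta_{M=M'}\,C_\cF\big(I_1(f_\infty)+\varepsilon I_{-1}(f_\infty)\big)+\sum_\gamma G(M,M';\gamma)I_\gamma(f_\infty).
\]
The last sum has finitely many nonzero terms. It runs over the nonscalar relevant $\gamma\in\GL_n(\Q)$ for which $\gamma^*=d_{M'}^{-1}\gamma d_M$ has these two properties:
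\begin{enumerate}
\item $\det\gamma^*=\pm1$;
\item the first and the last nonzero term of $\Delta_1(\gamma^*),\dots,\Delta_{n-1}(\gamma^*)$ are integers divisible by $c_0$.
\end{enumerate}
The Eisenstein term \eqref{eq:eis} involves only the prescribed local types, and vanishes if some $\rho_p$ is irreducible.
\end{theo}

We call the nonzero $|\Delta_j(\gamma^*)|$ the \emph{moduli}, and those in (2) the \emph{outer} moduli. For $n\le3$ every modulus is outer. The sum $G(M,M';\gamma)$, defined in \eqref{eq:G}, is a classical Kloosterman sum away from $S$ times local sums $\KL_{h_p}(\gamma)$ with $h_p=h_p^{\eta_p}$. Any other element of the Bernstein centre may serve as $h_p$. In particular one can isolate a single supercuspidal representation; see Remark~\ref{rem:single}.

\subsubsection{The generalized Kloosterman sums}
Call a function $h$ on the tempered dual of $\GL_n(F)$ \emph{admissible} if $h(\pi)=J_\pi(f)$ for some $f\in C_c^\infty(\GL_n(F))$. We shall see that $\KL_h(g):=I_g(f)$ depends only on $h$, and that $h^0$ and $h^1$ are admissible. Let $\mu$ be the Plancherel measure. For $\operatorname{Re}s\ll0$ expand
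\[
\gamma(s,\pi\times\tilde\tau,\psi)=\sum_l\gamma_l(\pi\times\tilde\tau)\,q^{-ls}.
\]
The next theorem computes the sums for all Weyl elements, by induction on $n$.

\begin{theo}\label{thm:rec}
Let $h$ be admissible and $\alpha\in F^\times$. Then $\KL_h(\alpha I_n)=\int h(\pi)\omega_\pi(\alpha)\,d\mu(\pi)$. If $1\le j<n$, $g'\in\GL_j(F)$ is relevant and $l=v(\det g')$, then
\[
\KL_h\begin{pmatrix}&\alpha I_{n-j}\\ \alpha g'&\end{pmatrix}=q^{l(n-j-2)/2}\,\KL_{h'}(g'),\qquad
h'(\tau)=\omega_\tau(-1)^{n-1}\int h(\pi)\,\omega_\pi(\alpha)\,\gamma_l(\pi\times\tilde\tau)\,d\mu(\pi),
\]
and $h'$ is admissible on $\GL_j(F)$.
\end{theo}

For example, let $\rho$ be the parameter of a supercuspidal $\sigma$, and let $g=\alpha\sm{}{I_{n-1}}{y}{}$ have unit determinant. With $l=v(y)$, the theorem and Lemma~\ref{lem:planch} give
\[
\KL_{h^0}(g)=C\,\omega_\sigma(\alpha)\frac{q^{l(n-2)/2}}{1-q^{-1}}\sum_{\cc(\sigma\otimes\bar\chi)=l}\chi\big((-1)^{n-1}y\big)\,\epsilon(\tfrac12,\sigma\otimes\bar\chi,\psi),
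\]
where $\chi$ runs over the unitary characters of $F^\times$ modulo unramified ones.

For supercuspidal types we control every modulus.

\begin{theo}\label{thm:sc}
Suppose that $\rho$ is irreducible. For $0\le j<n$ put $m_j=\frac1n\min_{\dim\tau=j}\cc(\rho\otimes\tau^\vee)$. If $h$ is a regular function on $\Omega$ and $\KL_h(g)\ne0$, then
\begin{equation}\label{eq:sc}
v(\Delta_j(g))-\frac jn\,v(\det g)\ \ge\ \sum_{i=0}^{j-1}(m_{n-1-i}-m_i)\qquad(1\le j<n).
\end{equation}
For $j=n-1$ the right side is $m_{n-1}=n-1+\sw(\rho\otimes\rho^\vee)/n$, and $\lceil m_{n-1}\rceil=k$. In this case equality holds for some $h$ and $g$, and one may take $h=h^0$ whenever $m_{n-1}$ is an integer.
\end{theo}

The numbers $m_j$ are computed in \eqref{eq:mj}. If $\sw(\rho)$ is prime to $n$, the right side of \eqref{eq:sc} is $j(n-j)\cc(\rho)/n$.

\subsubsection{The refined Petersson trace formula}
For $n=2$ the formula takes a familiar shape. Write $c_S$ for the $S$-part of $c$.

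\begin{cor}\label{cor:pet}
Let $n=2$ and $\kappa\ge3$, with $(-1)^\kappa=\varepsilon$. Let $\cF_\kappa\subset\cF$ consist of the holomorphic newforms of weight $\kappa$. For $m,m'$ prime to $S$,
\[
\frac{2\pi^2}{\kappa-1}\sum_{\varphi\in\cF_\kappa}w_\varphi\lambda_\varphi(m)\overline{\lambda_\varphi(m')}
=C_\cF\,\delta_{m=m'}+2\pi i^{-\kappa}\sum_{c_0\mid c}\frac{G(m,m';c)}{c}J_{\kappa-1}\Big(\frac{4\pi\sqrt{mm'}}c\Big),
\]
where $G(m,m';c)=S(m\bar c_S,m'\bar c_S;c/c_S)\prod_{p\in S}\KL_{h_p}\sm{}{-m'/c}{c/m}{}$.
\end{cor}

For the representations considered in \cite{Hu} one has $C_\cF=c_0=p^{\lceil\cc/2\rceil}$, and the main theorem there corresponds to one such family or a finite sum of them. The corollary also allows any nebentypus, odd weights, and all representations at $p=2$.

\subsubsection{Application to the large sieve and the density hypothesis}
Let $\cF(T)$ consist of the $\pi\in\cF$ for which $\pi_\infty$ is spherical with parameters bounded by $T$. Their conductors divide $N=\prod_{p\in S}p^{n+\sw(\rho_p)}$. For a prime $\ell\notin S$, let $\ell^{\sigma_\pi(\ell)}$ be the largest absolute value of a Satake parameter of $\pi_\ell$.

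\begin{theo}\label{thm:app}
For any complex numbers $a_m$ supported on $m\le c_0$ prime to $S$,
\[
\sum_{\pi\in\cF(T)}w_\pi\Big|\sum_m a_m\lambda_\pi(m)\Big|^2\ll_{n,T}C_\cF\sum_m|a_m|^2 .
\]
If $n\ge3$, then for all $\sigma\ge0$,
\[
\#\{\pi\in\cF(T):\sigma_\pi(\ell)\ge\sigma\}\ll_{n,T,\ell,\epsilon}N^\epsilon C_\cF\,c_0^{-2\sigma}\le N^\epsilon C_\cF^{\,1-\frac{2\sigma}{n-1}}.
\]
\end{theo}

The last exponent is that of Sarnak's density hypothesis, and the estimate is uniform in the types. It is often better than that. If every $\rho_p$ is irreducible and $n\mid\cc(\rho_p\otimes\rho_p^\vee)$, then $c_0=C_\cF^{2/n}$ and the exponent is $1-4\sigma/n$.

\begin{rem}
We expect that $c_0$ divides every modulus for every type. We prove this when $n\le3$, and when all $\rho_p$ are irreducible. In the other cases the inner moduli are given by Theorem~\ref{thm:rec}, but we prove no divisibility for them; Theorem~\ref{thm:app} does not need it. We prove no pointwise square-root cancellation, and we do not revisit the subconvexity application of \cite{Hu}.
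\end{rem}

\subsection{Basic strategies}
Hu builds his test function from minimal vectors and microlocal lifts, and computes with it directly. We use Howe vectors instead, in the form studied by Baruch \cite{Ba}. Their restriction to the mirabolic subgroup is independent of the representation. This gives a test function for any weight, and it lets us read off the orbital integrals from the Rankin--Selberg functional equation. The link between Bessel functions and gamma factors is old. Our recursion is a $p$-adic form, in families, of identities known over finite fields \cite{Ze}, and it is related to Chai's kernel formula \cite{Ch}.

To find the modulus we write the Plancherel integral as a nested contour integral, as in \cite{HO}, and show that it usually has no residues. What remains is an inequality between conductors of pairs, which we prove with the ultrametric of Bushnell and Henniart \cite{BH}. Theorem~\ref{thm:sc} also uses Whittaker functions supported on a single double coset, as in \cite{PS}. The passage from the modulus to the density theorem follows Blomer \cite{Bl}.

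\subsection{The structure of the paper}
Section~\ref{sec:pre} collects local facts, and Section~\ref{sec:test} constructs the test functions. Section~\ref{sec:kl} studies the Kloosterman sums and proves Theorems~\ref{thm:rec} and \ref{thm:sc}. The trace formulae are derived in Section~\ref{sec:tf} and applied in Section~\ref{sec:app}.

\section{Preliminaries}\label{sec:pre}
\subsection{Notations}\label{sec:not}
Let $\mathcal O$, $\mathfrak p$ and $v$ be the integers, maximal ideal and valuation of $F$. Let $\psi$ be an additive character of conductor $\mathcal O$. Write $G_n=\GL_n(F)$. Let $U=U_n$ be its upper unipotent subgroup, $P=P_n$ the mirabolic subgroup, and $K(m)$ the principal congruence subgroup of level $\mathfrak p^m$. Put $\psi(u)=\psi(\sum_a u_{a,a+1})$. We take $\vol(\mathcal O)=1$, product measures on unipotent groups, and $dg=|\det g|^{-n}\prod dg_{ab}$. The standard basis vectors are $\mathbf e_a$.

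For irreducible generic unitary $\pi$, the form
\[
\langle W,W'\rangle=\int_{U_{n-1}\backslash G_{n-1}}W\overline{W'}(\diag(g,1))\,dg
\]
is an invariant inner product on the Whittaker model $\mathcal W(\pi,\psi)$ \cite{Be}. In particular $W$ is determined by $W|_P$. Every element of $C_c^\infty(U\backslash P,\psi)$ is such a restriction \cite{GK}.

For $f\in C_c^\infty(G_n)$, define $W_{f,\pi}\in\mathcal W(\pi,\psi)$ and $J_\pi(f)$ by
\[
\langle W_{f,\pi},W\rangle=\int_{G_n}f\,\overline W\,dg\quad\text{for all }W,\qquad J_\pi(f)=W_{f,\pi}(1).
\]
Equivalently, $J_\pi(f)=\sum_W(\pi(f)W)(1)\overline{W(1)}$ over an orthonormal basis, where throughout $\pi(f)=\int f(g)\pi(g^{-1})\,dg$. The Whittaker--Plancherel formula (\cite[\S6.3]{SV}, \cite[\S2.14]{BP}, \cite[Lemma 4.4]{LM}) states that
\begin{equation}\label{eq:WP}
\Phi_f(g):=\int_Uf(ug)\bar\psi(u)\,du=\int W_{f,\pi}(g)\,d\mu(\pi).
\end{equation}
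The map $f\mapsto\Phi_f$ is onto $C_c^\infty(U\backslash G_n,\psi)$.

The relevant matrices represent the double cosets $UgU$ that carry a $(\psi,\psi)$-equivariant distribution. For relevant $g$ that distribution is
\[
I_g(f)=\int_{U\cap g^{-1}U^tg}\Phi_f(gu)\bar\psi(u)\,du .
\]
If all $I_g(f)$ vanish, then so do all $J_\pi(f)$, by induction on the Bruhat cells \cite{GK}. We use the same definitions at the real place, with $\R_{>0}$ divided out.

\subsection{The functional equation}
Let $1\le j<n$. For $g\in G_j$ and a $j\times(n-j)$ matrix $X=(x,Y)$ with first column $x$, put
\[
[g]=\begin{pmatrix}&I_{n-j}\\ g&\end{pmatrix},\qquad \mathbf n(x,Y)=\begin{pmatrix}I_j&X\\&I_{n-j}\end{pmatrix}.
\]
Let $\tau$ be a tempered representation of $G_j$, and let $W'\in\mathcal W(\tau,\psi)$. After the substitution $g\mapsto w_j\,g^{-t}$, with $w_j$ the long Weyl element, the functional equation of \cite[Theorem 2.7]{JPSS} reads
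\begin{multline}\label{eq:FE}
\int_{U_j\backslash G_j}\int W([g]\mathbf n(0,Y))\overline{W'(g)}\,|\det g|^{s-1+\frac{n-j}2}\,dY\,dg\\
=\omega_\tau(-1)^{n-1}\gamma(s,\pi\times\tilde\tau,\psi)\int_{U_j\backslash G_j}W(\diag(g,I))\overline{W'(g)}\,|\det g|^{s-\frac{n-j}2}\,dg .
\end{multline}
The left side converges for $\operatorname{Re}s\ll0$. We shall use that $[g]\mathbf n(0,Y)$ sends $\mathbf e_{j+1}$ to $\mathbf e_1$.

\subsection{The Plancherel measure on $\Omega$}
Put $Q_i=q^{t_i}$. For $\pi\in\Omega$ write $\rho_\pi=\bigoplus_i\bigoplus_{a=1}^{e_i}\rho_i|\cdot|^{s_{ia}}$ and $z_{ia}=Q_i^{-s_{ia}}$. The regular functions on $\Omega$ form the ring $\C[\Omega]$ of Laurent polynomials that are symmetric in each block $z_{i1},\dots,z_{ie_i}$. This ring is the Bernstein centre of the component. We give $z_{ia}$ the degree $t_i$. Note that $h^0=\prod_i\prod_{a,b}(1-Q_i^{-1}z_{ia}/z_{ib})$.

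We also record that $t_i$ divides $n_i$ and every $\cc(\rho_i\otimes\tau)$. This is because the determinant and the $\epsilon$-factors are unchanged by the $t_i$ unramified twists that fix $\rho_i$.

Let $\CT$ denote the constant term, and put
\[
D_\eta(z_1,\dots,z_e;Q)=\prod_{a<b}\frac{1-z_a/z_b}{1-\eta Qz_a/z_b},
\]
expanded in powers of $z_a/z_b$ with $a<b$.

\begin{lem}\label{lem:planch}
For $H\in\C[\Omega]$ we have $\int H\,h^\eta\,d\mu=C\cdot\CT\big[H\prod_iD_\eta(z_{i1},\dots,z_{ie_i};Q_i)\big]$. In particular $\int h^\eta\,d\mu=C$.
\end{lem}

\begin{proof}
The Plancherel density is given by the regularized adjoint gamma factor at $0$ (\cite{HII}, \cite[\S2.13]{BP}). On the tempered representations with trivial monodromy this says that
\begin{equation}\label{eq:dens}
d\mu=q^{\cc(\rho\otimes\rho^\vee)/2}\,h^0(z)^{-1}\prod_i\frac1{e_i!}\prod_{a\ne b}(1-z_{ia}/z_{ib})\,dz ,
\end{equation}
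where $dz$ is the probability measure on the torus $|z_{ia}|=1$. The weight $h^0$ vanishes on the rest of the tempered spectrum. So the case $\eta=0$ follows from Weyl's denominator formula.

Let $\eta=1$. By the transfer of measure formula \cite{AP}, $\mu$ on $\Omega$ is proportional to the product of the Plancherel measures of the Iwahori components of the groups $\GL_{e_i}$, taken over fields with residue cardinalities $Q_i$. By \eqref{eq:dens} the ratio is $q^{\cc(\rho\otimes\rho^\vee)/2}$. Moreover
\[
\cc(\rho^1\otimes\rho^{1\vee})=\cc(\rho\otimes\rho^\vee)+\sum_it_ie_i(e_i-1).
\]
We may therefore assume that $\rho=1^{\oplus e}$ and $q=Q$.

Let $\tr$ be the trace on the Iwahori--Hecke algebra with $\tr(1)=1$. Let $E_+$ and $E_-$ be the idempotents of the trivial and sign characters of the finite Hecke algebra, and put $R(Q)=\sum_{w\in S_e}Q^{\operatorname{length}(w)}$. Macdonald's spherical Plancherel formula, which is a case of \eqref{eq:dens}, gives
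\[
\tr(HE_+)=R(Q)^{-1}\CT\Big[H\prod_{a<b}\frac{1-z_a/z_b}{1-Q^{-1}z_a/z_b}\Big].
\]
This is an identity of rational functions of $Q^{1/2}$ in the generic Hecke algebra. The normalized generators satisfy $(T_s-Q^{1/2})(T_s+Q^{-1/2})=0$. Hence $Q^{1/2}\mapsto-Q^{-1/2}$ extends to a semilinear automorphism fixing all normalized $T_w$. It fixes the Bernstein elements, is compatible with $\tr$, and exchanges $E_+$ and $E_-$. Thus
\[
\tr(HE_-)=R(1/Q)^{-1}\CT[HD_1].
\]
Every tempered representation in $\Omega$ is induced from twists of Steinberg representations, so it contains the sign character exactly once. Therefore $\tr(HE_-)=\vol(\mathrm{Iw})\int H\,d\mu$, where $\mathrm{Iw}$ is the Iwahori subgroup. Finally
\[
\vol(\mathrm{Iw})R(1/Q)=Q^{-e(e-1)/2}\prod_{b=1}^e(1-Q^{-b})=h^1/C.\qedhere
\]
\end{proof}

\subsection{Swan exponents of pairs}
We quote the following from \cite[\S\S4--5]{BH}, transported to $W_F$ by the Langlands correspondence. In the notation there, $\A$ is the distance between endo-classes and $1/d_\sigma$ is the slope of the structure function. The values of $d_\sigma$ are the degrees of the successive approximations to a simple stratum for $\sigma$, and these approximations supply the $\sigma'$ in (c).

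\begin{lem}[Bushnell--Henniart]\label{lem:BH}
There is an ultrametric pseudo-distance $\A$ on the irreducible representations of $W_F$, which vanishes between unramified twists. For each irreducible $\sigma$ there is a nonincreasing step function $d_\sigma:(0,\infty)\to\mathbb N$, eventually equal to $1$. Away from the jumps of $d_\sigma$ they satisfy:
\begin{enumerate}
\item[(a)] $\displaystyle\frac{\sw(\sigma\otimes\sigma'^\vee)}{\dim\sigma\dim\sigma'}=\int_0^\infty\Big(1-\frac{1_{x>\A(\sigma,\sigma')}}{d_\sigma(x)}\Big)dx$;
\item[(b)] $d_\sigma(x)$ divides $\dim\sigma$, and $d_\sigma(x)=d_{\sigma'}(x)$ for $x>\A(\sigma,\sigma')$;
\item[(c)] if $d_\sigma=d$ on $(x_0,x_1)$, there is $\sigma'$ of dimension $d$ with $\A(\sigma,\sigma')\le x_0$.
\end{enumerate}
\end{lem}

For a semisimple $\tau$ and a set $B$ of irreducible representations, let $\tau(B)$ be the total dimension of the constituents of $\tau$ that lie in $B$. Let $B_x$ be the open ball of radius $x$ about $\rho_i$, and put $u_\tau(x)=\tau(B_x)/d_{\rho_i}(x)$. By (b) this is an integer, and by (a)
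\begin{equation}\label{eq:sw}
\frac{\sw(\rho_i\otimes\tau^\vee)}{n_i}=\int_0^\infty\big(\dim\tau-u_\tau(x)\big)\,dx .
\end{equation}

\section{Howe vectors and test functions}\label{sec:test}
For $m\ge1$ let $H_m=H_m^{(n)}$ be the group of matrices with $g_{ab}-\delta_{ab}\in\mathfrak p^{m(1+2a-2b)}$. It is a diagonal conjugate of $K(m)$, and $\psi_m(g)=\psi(\sum_ag_{a,a+1})$ is a character of it. We have $H_m=U(m)\bar B(m)$, where $U(m)=U\cap H_m$ and $\bar B(m)\subset K(m)$ is lower triangular.

\begin{lem}\label{lem:howe}
Let $W\in\mathcal W(\pi,\psi)$ be fixed by $K(m)$. Then
\[
W_m=\vol(U(m))^{-1}\int_{U(m)}\bar\psi(u)\,\pi(u)W\,du
\]
transforms under $H_m$ by $\psi_m$, and $W_m(1)=W(1)$. If a Whittaker function transforms under $H_m$ by $\psi_m$, then its restriction to $P$ is supported on $U(P\cap H_m)$.
\end{lem}

\begin{proof}
The character $\psi_m$ is trivial on $\bar B(m)$. So $W_m$ is the projection of $W$ to the $\psi_m$-isotypic space, which gives the first claim.

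Suppose that an equivariant function is nonzero at $\diag(g,1)$. Translating by the last column $x$ of an element of $U(m)$ gives $\psi(\mathbf e_{n-1}^tgx)=\psi(x_{n-1})$. This holds for all such $x$ exactly when the last row of $g$ is the last row of an element of $H_m^{(n-1)}$. So $g\in P_{n-1}H_m^{(n-1)}$, and we conclude by induction on $n$.
\end{proof}

Hence the $\psi_m$-isotypic space of $\pi$ has dimension at most one. When it is nonzero, it is spanned by a vector $W^\circ_\pi$ with $W^\circ_\pi(1)=1$. Both $W_\pi^\circ|_P$ and $\|W_\pi^\circ\|$ are independent of $\pi$.

\begin{prop}\label{prop:test}
\begin{enumerate}
\item For $h\in\C[\Omega]$, extended by zero, there is $f\in C_c^\infty(G_n)$ with $J_\pi(f)=h(\pi)$ for all generic unitary $\pi$.
\item Let $f\in C_c^\infty(G_n)$ and $h(\pi)=J_\pi(f)$. For all large $m$, the function
\begin{equation}\label{eq:Phi}
\Phi=\int h(\pi)W_\pi^\circ\,d\mu(\pi)
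\end{equation}
is compactly supported modulo $U$, and it may replace $\Phi_f$ in the definition of $I_g(f)$. In particular $I_g(f)$ depends only on $h$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Take $m\ge n+\sw(\rho)$. The newvector of any $\pi\in\Omega$ is then fixed by $K(m)$, and it is nonzero at $1$ \cite{JPSS0}. So $W_\pi^\circ$ exists. Put $f_m=\|W^\circ\|^2\vol(H_m)^{-1}\psi_m1_{H_m}$. If $W_1$ is the projection of $W$ to the line $\C W_\pi^\circ$, then
\[
\int f_m\overline W=\|W^\circ\|^2\,\overline{W_1(1)}=\langle W^\circ_\pi,W\rangle .
\]
Thus $W_{f_m,\pi}=W_\pi^\circ$ and $J_\pi(f_m)=1$ on $\Omega$. Now apply to $f_m$ the element $h$ of the Bernstein centre.

(2) Take $m$ so that $f$ is right $K(m)$-invariant. Then every $W_{f,\pi}$ is fixed by $K(m)$. By Lemma~\ref{lem:howe}, its average over $U(m)$ against $\bar\psi$ is $h(\pi)W_\pi^\circ$, read as zero if $h(\pi)=0$. By \eqref{eq:WP}, $\Phi$ is the same average of $\Phi_f$. This averaging does not change $I_g$, which is $(U,\psi)$-equivariant.
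\end{proof}

Replacing $f$ by $f(\alpha\,\cdot)$, or by $g\mapsto\overline{f(g^{-1})}$, we obtain
\begin{equation}\label{eq:sym}
\KL_h(\alpha g)=\KL_{h\cdot\omega(\alpha)}(g),\qquad \KL_{\bar h}(g)=\overline{\KL_h(g^{-1})} .
\end{equation}

\section{The generalized Kloosterman sums}\label{sec:kl}
\subsection{Proof of Theorem \ref{thm:rec}}
By \eqref{eq:sym} we may take $\alpha=1$. The formula for $\KL_h(I_n)$ is \eqref{eq:WP} at $g=1$.

Let $\Phi$ be as in \eqref{eq:Phi}. For $g\in G_j$ with $v(\det g)=l$, put
\[
\Phi^\flat(g)=\iint\Phi([g]\mathbf n(x,Y))\,\bar\psi(x_j)\,dx\,dY,
\]
and put $\Phi^\flat(g)=0$ for other $g$. On the set $v(\det g)=l$, the map $(U_jg,X)\mapsto U[g]\mathbf n(X)$ is a closed embedding into $U\backslash G_n$. So the integral has compact support and $\Phi^\flat\in C_c^\infty(U_j\backslash G_j,\psi)$. Choose $f'\in C_c^\infty(G_j)$ with $\Phi_{f'}=\Phi^\flat$. Directly from the definitions, $\KL_h([g'])=I_{g'}(f')$. It remains to compute $J_\tau(f')$.

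Fix a tempered $\tau$ and $W'\in\mathcal W(\tau,\psi)$. For a lattice $L\subset F^j$ put
\[
W_{\pi,L}=\int_L\bar\psi(x_j)\,\pi(\mathbf n(x,0))W_\pi^\circ\,dx .
\]
Then $W_{\pi,L}(\diag(g,I))$ equals $\vol(L)W_\pi^\circ(\diag(g,I))$ if the last row of $g$ lies in $\mathbf e_j^t+L^\perp$, and is zero otherwise. By Lemma~\ref{lem:howe}, $W_\pi^\circ(\diag(g,I))$ is independent of $\pi$, has compact support modulo $U_j$, and vanishes unless $|\det g|=1$.

Let $W''\in\mathcal W(\tau,\psi)$ be the function whose restriction to $P_j$ is $W_\pi^\circ(\diag(\cdot,I))$. Then $W''(1)=1$. For $L$ large, independently of $\pi$, the integral on the right of \eqref{eq:FE} for $W=W_{\pi,L}$ equals $\langle W'',W'\rangle$. Comparing the coefficients of $q^{-ls}$ in \eqref{eq:FE} gives
\begin{equation}\label{eq:coef}
\int_{v(\det g)=l}\int W_{\pi,L}([g]\mathbf n(0,Y))\overline{W'(g)}\,dY\,dg
=q^{l(n-j-2)/2}\,\omega_\tau(-1)^{n-1}\gamma_l(\pi\times\tilde\tau)\,\langle W'',W'\rangle .
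\end{equation}

The left side is a finite sum, over a set independent of $\pi$. To see this, let $\diag(y_1,\dots,y_n)$ be the torus part of $[g]\mathbf n(0,Y)$ in the Iwasawa decomposition. Then $|y_1|=1$, since the matrix sends $\mathbf e_{j+1}$ to $\mathbf e_1$. The ratios $|y_a/y_{a+1}|$ are bounded above on the support of $W_{\pi,L}$, in terms of its level. As $|y_1\cdots y_n|=q^{-l}$, all $y_a$ lie in a compact set.

We may therefore integrate \eqref{eq:coef} against $h\,d\mu$. For $L$ large the left side becomes $\int_{U_j\backslash G_j}\Phi^\flat\,\overline{W'}=\langle W_{f',\tau},W'\rangle$. Hence $W_{f',\tau}=q^{l(n-j-2)/2}h'(\tau)W''$. Evaluating at $1$ finishes the proof.\qed

\subsection{The outer moduli}
\begin{lem}\label{lem:res}
Let $0\le e'<e$ and $r\in\mathbb Z$. Expand
\[
\phi(Z)=Z^r\prod_{c=1}^{e'}\frac{1-\beta_cZ}{1-(Q\beta_cZ)^{-1}}
\]
in powers of $Z^{-1}$. If $r+\eta e'>0$, then $\CT[\phi(z_1)\cdots\phi(z_e)D_\eta(z;Q)]=0$.
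\end{lem}

\begin{proof}
The constant term is a Laurent polynomial in the $\beta_c$, so we may take them generic. It is an integral against $\prod dz_a/(2\pi iz_a)$ over circles $1\ll|z_1|\ll\dots\ll|z_e|$. We evaluate the integrals in $z_1,z_2,\dots,z_{e'+1}$ in turn, by the residues inside.

Suppose that $z_1,\dots,z_{b-1}$ have been placed at points $(Q\beta_c)^{-1}$ with distinct $c$, where $b\le e'+1$. Consider the integrand as a function of $z_b$.
\begin{itemize}
\item At $0$, $\phi$ has order $r+e'$ and $D_\eta$ has order $-(1-\eta)(b-1)$. The total is at least $r+\eta e'\ge1$, so there is no residue.
\item If $z_a=(Q\beta_c)^{-1}$ with $a<b$, the factor $1-z_a/z_b$ cancels the pole of $\phi$ at $z_a$. The factor $1-\beta_cz_b$ cancels the possible pole of $D_\eta$ at $Qz_a$.
\item The poles involving $z_{b'}$ with $b'>b$ lie outside the circle.
\end{itemize}
So $z_b$ must go to a point $(Q\beta_c)^{-1}$ with a new $c$. For $b=e'+1$ none is left.
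\end{proof}

Put $\theta_i=(1-\eta)t_i/n_i\in[0,1]$, and
\begin{equation}\label{eq:ki}
k_i=n-1-\theta_i(e_i-1)+\frac{\sw(\rho_i\otimes\rho^\vee)}{n_i}=\frac{\cc(\rho_i\otimes\rho^{\eta\vee})+t_i}{n_i}-1 .
\end{equation}
Since $t_i$ divides both $n_i$ and $\cc(\rho_i\otimes\rho^{\eta\vee})$, we have $k=\min_i\lceil k_i\rceil$.

\begin{lem}\label{lem:tree}
Let $\tau$ be a semisimple representation of $W_F$ of dimension $j$, with $1\le j<n$. Let $e_i'$ be the number of its constituents that are unramified twists of $\rho_i$. There is an $i$ with $e_i'<e_i$ and
\[
(n-j)\Big(j-\theta_ie_i'+\frac{\sw(\rho_i\otimes\tau^\vee)}{n_i}\Big)\ge k_i .
\]
\end{lem}

\begin{proof}
We first note that for integers $u,u'$,
\begin{equation}\label{eq:elem}
1\le u\le n,\quad 0\le u'\le ju/n\quad\Longrightarrow\quad(n-j)(j-u')\ge n-u .
\end{equation}
For $j=n-1$, use $u'<u$. For $j=1$, either $u=n$ or $u'=0$. For the other $j$ we have $j(n-j)\ge n$ and $j-u'\ge j(n-u)/n$.

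As $x$ decreases to $0$, the balls of radius $x$ give finer and finer partitions of the constituents of $\rho\oplus\tau$. We refine once more, into classes under unramified twist. The whole set $B$ satisfies
\[
\rho(B)>0,\qquad \tau(B)/j\le\rho(B)/n .
\]
If a set with this property is partitioned, one of the parts has it too. Following such parts, we arrive at the class of some $\rho_i$. For this $i$ we have $u_\tau(x)\le ju_\rho(x)/n$ for almost all $x$, and $e_i'\le je_i/n<e_i$.

Now \eqref{eq:sw} and \eqref{eq:elem} give $(n-j)\sw(\rho_i\otimes\tau^\vee)\ge\sw(\rho_i\otimes\rho^\vee)$. It remains to check that
\[
(n-j)(j-\theta e_i')\ge n-1-\theta(e_i-1)\qquad(0\le\theta\le1).
\]
Both sides are affine in $\theta$. The case $\theta=0$ is clear, and the case $\theta=1$ is \eqref{eq:elem}.
\end{proof}

\begin{prop}\label{prop:mod}
Suppose that $\KL_{h^\eta}(g)\ne0$. Then $v(\det g)=0$. If $g$ is not scalar, the first and the last nonzero term of $\Delta_1(g),\dots,\Delta_{n-1}(g)$ have valuation at least $k$.
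\end{prop}

\begin{proof}
Put $\nu=-v(\alpha)$. On $\Omega$, $\omega_\pi(\alpha)$ is a constant times $\prod z_{ia}^{-\nu n_i/t_i}$. The functional in Lemma~\ref{lem:planch} kills every term of nonzero degree. This settles the case $g=\alpha I_n$.

Otherwise $g=\alpha[g']$ with $g'\in G_j$, and $\Delta_j(g)$ is the last nonzero minor. In Theorem~\ref{thm:rec} we have $h'(\tau)\ne0$ for some $\tau$. Write $\tau$ also for $\rho_\tau$. Gamma factors are multiplicative and do not see the monodromy, so $\gamma(s,\pi\times\tilde\tau,\psi)=\prod_{i,a}\Gamma_i(z_{ia}Q_i^{-s})$ with
\[
\Gamma_i(Z)=\epsilon_i\,Z^{\cc(\rho_i\otimes\tau^\vee)/t_i}\prod_{c=1}^{e_i'}\frac{1-\beta_{ic}Z}{1-(Q_i\beta_{ic}Z)^{-1}}
\]
for some nonzero constants $\epsilon_i,\beta_{ic}$. Put $\phi_i(Z)=Z^{-\nu n_i/t_i}\Gamma_i(Z)$. Up to a constant, $\omega_\pi(\alpha)\gamma_l(\pi\times\tilde\tau)$ is the part of degree $l-n\nu$ in $\prod_{i,a}\phi_i(z_{ia})$.

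By Lemma~\ref{lem:planch} we must have $l=n\nu$. That is, $v(\det g)=0$ and $v(\Delta_j(g))=(n-j)\nu$. Moreover, $h'(\tau)$ is a constant times $\prod_i\CT[D_\eta\prod_a\phi_i(z_{ia})]$. So Lemma~\ref{lem:res} shows that, for every $i$ with $e_i'<e_i$,
\[
\nu\ge\frac{\cc(\rho_i\otimes\tau^\vee)+\eta t_ie_i'}{n_i}=j-\theta_ie_i'+\frac{\sw(\rho_i\otimes\tau^\vee)}{n_i}.
\]
By Lemma~\ref{lem:tree}, the integer $v(\Delta_j(g))$ is at least $k_i$ for some $i$, hence at least $k$.

For the first nonzero minor, apply this to $g^{-1}$. This is allowed by \eqref{eq:sym}, and $\Delta_j(g^{-1})=\pm\Delta_{n-j}(g)/\det g$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sc}}
Let $\sigma$ be the supercuspidal representation with parameter $\rho$. Write $d=d_\rho$, $t=t_1$ and $z=z_{11}$.

\emph{Step 1: the numbers $m_j$.} We claim that
\begin{equation}\label{eq:mj}
m_j=j+\int_0^\infty\big(j-\lfloor j/d(x)\rfloor\big)\,dx .
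\end{equation}
For $\dim\tau=j<n$, the representation $\rho\otimes\tau^\vee$ has no inertia invariants, and $u_\tau\le\lfloor j/d\rfloor$. So \eqref{eq:sw} gives the inequality $\ge$.

Let $d_1>d_2>\dots>d_s=1$ be the values of $d$, and let $\sigma_1,\dots,\sigma_s$ be unitary representations as in Lemma~\ref{lem:BH}(c). By part (b) of that lemma, $d_{a+1}\mid d_a$. Expand $j=\sum b_ad_a$ greedily, starting with $d_1$. Then $\tau=\bigoplus\sigma_a^{\oplus b_a}$ has $u_\tau=\lfloor j/d\rfloor$, which proves \eqref{eq:mj}.

Since $d(x)\mid n$, we have $\lfloor j/d\rfloor+\lfloor(n-1-j)/d\rfloor=n/d-1$. Hence
\begin{equation}\label{eq:dual}
m_j+m_{n-1-j}=m_{n-1}=n-1+\sw(\rho\otimes\rho^\vee)/n .
\end{equation}
By \eqref{eq:ki}, $\lceil m_{n-1}\rceil=k$.

\emph{Step 2: equality for $j=n-1$.} Take a tempered $\tau$ of $G_{n-1}$ that attains the minimum, and put $l=nm_{n-1}$. On $\Omega$, $\gamma_l(\pi\times\tilde\tau)$ is a nonzero multiple of $z^{l/t}$. Choose $\alpha$ and a monomial $h$ such that $h\cdot\omega(\alpha)$ is a nonzero multiple of $z^{-l/t}$. If $m_{n-1}$ is an integer, we take $h=h^0$ and $v(\alpha)=-m_{n-1}$.

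Then $h'(\tau)\ne0$. So the function $f'$ in the proof of Theorem~\ref{thm:rec} has a nonzero orbital integral, at some $g'$ with $v(\det g')=l$. For $g=\alpha[g']$ we get $\KL_h(g)\ne0$, and the left side of \eqref{eq:sc} with $j=n-1$ is $l/n=m_{n-1}$.

\emph{Step 3: the support.} By \cite{BK}, $\sigma$ is compactly induced from a representation $\Lambda$ of an open subgroup $\mathbf J$ that is compact modulo the centre. By Mackey theory and the uniqueness of Whittaker models, the Whittaker functional is supported on one double coset in $U\backslash G_n/\mathbf J$. After conjugating $\mathbf J$, we obtain $W_0\in\mathcal W(\sigma,\psi)$ supported on $U\mathbf J$ with $W_0(1)=1$.

There is an ultrametric norm on $F^n$ with $\|y\xi\|=|\det y|^{1/n}\|\xi\|$ for all $y\in\mathbf J$ and $\xi\in F^n$. It has an orthogonal basis adapted to the standard flag. After a further conjugation by an element of $U$, this is the standard basis. Write $\|\mathbf e_a\|=q^{x_a}$. For $y\in\mathbf J$ we have $|y_{ab}|\le|\det y|^{1/n}q^{x_b-x_a}$, so
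\begin{equation}\label{eq:norm}
v(\Delta_j(g))-\frac jnv(\det g)\ge\sum_{a=1}^j(x_{n+1-a}-x_a)\qquad(g\in U\mathbf JU).
\end{equation}
For large $m$, the vector $W^\circ_\sigma$ is an average of $W_0$ over $U(m)$, and the other $W_\pi^\circ$ with $\pi\in\Omega$ are its twists. So \eqref{eq:Phi} shows that $\KL_h$ is supported on $U\mathbf JU$. In particular, Step 2 gives
\begin{equation}\label{eq:upper}
x_n-x_1\le m_{n-1}.
\end{equation}

\emph{Step 4: the norm.} Let $1\le j<n$. If $\diag(g,I)\in Uy$ with $y\in\mathbf J$, then $y$ fixes the row vector $\mathbf e_n^t$. The dual norm then shows that $|\det y|=1$. So $W_0(\diag(g,I))$ is a nonzero function, compactly supported modulo $U_j$, which vanishes unless $|\det g|=1$. By \eqref{eq:WP} for $G_j$, there are $\tau$ and $W'$ for which the integral on the right of \eqref{eq:FE} is a nonzero constant.

The gamma factor is a nonzero multiple of $q^{-ls}$, where $l=\cc(\rho\otimes\rho_\tau^\vee)\ge nm_j$. Hence $W_0$ is nonzero at some $[g]\mathbf n(0,Y)$ with $v(\det g)=l$. Write this matrix as $uy$ with $u\in U$ and $y\in\mathbf J$. Then $y\mathbf e_{j+1}=\mathbf e_1$, and taking norms gives
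\[
x_{j+1}-x_1=l/n\ge m_j .
\]
The same argument applies to the Whittaker function $W_0(w_ng^{-t}w_n)$ of $\tilde\sigma$, for which $x_a$ is replaced by $-x_{n+1-a}$. It gives $x_n-x_{n-j}\ge m_j$. Adding the two inequalities, for $j$ and $n-1-j$, we find
\[
x_n-x_1\ge m_j+m_{n-1-j}=m_{n-1}.
\]
By \eqref{eq:upper} equality holds throughout, so $x_{j+1}-x_1=m_j$. Now \eqref{eq:norm} is \eqref{eq:sc}.\qed

\section{A refined Kuznetsov trace formula}\label{sec:tf}
\subsection{Test function}
Let $\psi$ be the standard character of $\A_\Q/\Q$, with $\psi_\infty(x)=e(x)$. For $p\in S$ take any $h_p\in\C[\Omega_p]$, and let $f_p$ be given by Proposition~\ref{prop:test}. Outside $S$, give the standard maximal compact subgroup $K^S$ volume one, and put
\[
f^S(g)=1_{K^S}(d_{M'}^{-1}gd_M).
\]
Let $f$ be the product of $f_\infty$, the $f_p$ and $f^S$. The operator $\varphi\mapsto\int f(g)\varphi(\cdot\,g^{-1})\,dg$ has kernel $\sum_{\gamma\in\GL_n(\Q)}f(y^{-1}\gamma x)$. We integrate the kernel against $\bar\psi(x)\psi(y)$ over the compact set $(U(\Q)\backslash U(\A_\Q))^2$, and multiply by $\delta(d_Md_{M'})^{1/2}$. Here $\delta$ is the modular character of the real Borel subgroup.

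\subsection{Spectral side}
The spectral expansion of the kernel converges absolutely and locally uniformly \cite{Ar}. Residual representations, and Eisenstein series induced from them, have no Whittaker coefficients.

Let $\varphi$ be a factorizable cusp form in $\pi$, whose Whittaker function $W^S$ outside $S$ is spherical with $W^S(1)=1$. By \cite{JS} (see also \cite[\S4]{LM}),
\[
\|\varphi\|^2=\operatorname{Res}_{s=1}L^S(s,\pi\times\tilde\pi)\prod_{v\in S\cup\{\infty\}}\langle W_v,W_v\rangle ,
\]
once the real inner product is scaled by a suitable constant. That constant does not depend on $S$ or $\pi$, because the normalized spherical vector at $p$ has $\|W_p\|^2=\vol(\GL_n(\mathbb Z_p))L(1,\pi_p\times\tilde\pi_p)$.

We have $A_\pi(M)=\delta(d_M)^{1/2}W^S(d_M)$ by definition. So $\pi$ contributes
\[
\frac{\prod_{p\in S}h_p(\pi_p)}{\operatorname{Res}_{s=1}L^S(s,\pi\times\tilde\pi)}A_\pi(M)\overline{A_\pi(M')}J_{\pi_\infty}(f_\infty)
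\]
if it is unramified outside $S$, and $0$ otherwise.

A representation induced from unitary cuspidal data is irreducible, unitary and generic. Whittaker functionals and invariant inner products are unique up to scalars. So its global Bessel distribution is a nonnegative multiple of the product of the local ones. The continuous spectrum therefore contributes
\begin{equation}\label{eq:eis}
\mathrm{Eis}=\int\prod_{p\in S}h_p(\pi_p)\,A_\pi(M)\overline{A_\pi(M')}J_{\pi_\infty}(f_\infty)\,d\nu(\pi).
\end{equation}
Here $\nu$ is a positive measure on the induced representations that are unramified outside $S$, and it depends only on $n$ and $S$. No such representation is supercuspidal at any place.

\subsection{Geometric side}
By the Bruhat decomposition, the geometric side is $\sum_\gamma G(M,M';\gamma)I_\gamma(f_\infty)$ over the relevant $\gamma\in\GL_n(\Q)$, where
\begin{equation}\label{eq:G}
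G(M,M';\gamma)=\delta(d_Md_{M'})^{1/2}\,I_\gamma(f^S)\prod_{p\in S}\KL_{h_p}(\gamma).
\end{equation}
Only finitely many terms are nonzero, since $f$ has compact support. If $I_\gamma(f^S)\ne0$, then $\gamma^*\in UK^SU$ outside $S$. So at these primes $\det\gamma^*$ is a unit and every $\Delta_j(\gamma^*)$ is integral.

Now take $h_p=h_p^{\eta_p}$. At $p\in S$ the matrices $d_M$ and $d_{M'}$ have unit entries. So Proposition~\ref{prop:mod} gives conditions (1) and (2) of Theorem~\ref{thm:main} for the nonscalar $\gamma$.

If $\gamma$ is scalar, the diagonal matrix $\gamma^*$ lies in $UK^SU$, so its entries are units outside $S$. By Proposition~\ref{prop:mod} they are units at $S$ too. Hence $\gamma=\pm1$ and $M=M'$. In this case $I_\gamma(f^S)=\delta(d_M)^{-1}$, and Lemma~\ref{lem:planch} gives $G(M,M;1)=C_\cF$ and $G(M,M;-1)=\varepsilon C_\cF$. This proves Theorem~\ref{thm:main}.\qed

\begin{rem}\label{rem:single}
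Suppose that $\rho_p$ is irreducible. All $\pi\in\cF$ have the same central character $\omega$, because the types determine it on $\widehat{\mathbb Z}^\times$. Twist $\rho_p$ by an unramified character so that $\det\rho_p=\omega_p$. Then $z^{n/t}=1$ for every $\pi\in\cF$. The weight $h_p=h^0\cdot\frac tn\sum_{r=0}^{n/t-1}z^{-r}$ therefore selects exactly the $\pi$ for which $\pi_p$ has parameter $\rho_p$. Theorem~\ref{thm:sc} gives the support of its Kloosterman sums.
\end{rem}

\subsection{Proof of Corollary \ref{cor:pet}}
Let $f_\infty$ be the matrix coefficient of the lowest weight vector in the discrete series of weight $\kappa$. For $\kappa\ge3$ it is integrable, and the unfolding above converges absolutely, as in \cite{KL}. Only holomorphic cusp forms of weight $\kappa$ contribute. For these, $J_{\pi_\infty}(f_\infty)/I_1(f_\infty)$ is an absolute constant divided by the formal degree, which is proportional to $\kappa-1$. The case $S=\emptyset$, $\kappa=12$ of the classical Petersson formula identifies the constant as the one stated.

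The function $f_\infty$ is supported on matrices of positive determinant, and $\gamma$ and $-\gamma$ contribute equally. So we need only $\gamma=1$ and $\gamma=\sm{}{-m'/c}{c/m}{}$ with $c>0$ and $c_0\mid c$.

On $\mathrm{SL}_2(\R)$, $\Phi_{f_\infty}(g)$ is a multiple of $j(g,i)^{-\kappa}e(gi)$. With $b=c/\sqrt{mm'}$ we get
\[
\frac{I_\gamma(f_\infty)}{I_1(f_\infty)}=\int_{\operatorname{Im}z=1}(bz)^{-\kappa}e\Big(-z-\frac1{b^2z}\Big)dz=2\pi i^{-\kappa}\,b^{-1}J_{\kappa-1}(4\pi/b).
\]
Conjugating the unipotent variables by $d_M$ and $d_{M'}$ gives $I_\gamma(f^S)=(mm')^{-1}S(m\bar c_S,m'\bar c_S;c/c_S)$. Inserting these values in \eqref{eq:G} proves the corollary.\qed

\section{Application to the large sieve and the density hypothesis}\label{sec:app}
\subsection{The large sieve}
We choose $f_\infty$ so that $\pi_\infty(f_\infty)=\sum_\phi\pi_\infty(\phi)^*\pi_\infty(\phi)$, for finitely many bump functions $\phi$ near the identity. We take their supports so small that
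\begin{equation}\label{eq:small}
|\Delta_j(g)|<|\det g|^{j/n}\qquad(1\le j<n)
\end{equation}
on the support of $f_\infty$. For every generic unitary $\pi_\infty$ we then have $J_{\pi_\infty}(f_\infty)\ge0$, and
\[
J_{\pi_\infty}(f_\infty)\ge\Big|\int\phi\,\overline W\Big|^2\Big/\|W\|^2
\]
for each $\phi$ and each nonzero Whittaker function $W$.

We can arrange that $J_{\pi_\infty}(f_\infty)\gg_{n,T}1$ on $\cF(T)$. The real parts of the parameters of $\pi_\infty$ are at most $\frac12-\frac1{n^2+1}$ in absolute value \cite{LRS}. On the resulting compact set of parameters, the completed spherical Whittaker function varies continuously and is never identically zero. Its norm is bounded there, by Stade's formula \cite{St}. Near any given parameter, take for $W$ a translate of this function with $W(1)\ne0$, and a small enough $\phi$. Finitely many such neighbourhoods cover the compact set.

Apply Theorem~\ref{thm:main} with $M=(m,1,\dots,1)$ and $M'=(m',1,\dots,1)$, where $m,m'\le c_0$. Suppose that a nonscalar $\gamma$ contributes, and let $c=|\Delta_j(\gamma^*)|\ge c_0$ be an outer modulus. Then $|\Delta_j(\gamma)|=c/m$ and $|\det\gamma|=m'/m$. Both quantities are constant on $U\gamma U$. So \eqref{eq:small} gives
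\[
c<m^{1-j/n}m'^{\,j/n}\le c_0,
\]
a contradiction. Thus only the diagonal term is present.

Multiply by $a_m\bar a_{m'}$ and sum over $m$ and $m'$. Every term of the spectral side, including \eqref{eq:eis}, is nonnegative. Keeping only $\cF(T)$ proves the first part of Theorem~\ref{thm:app}.

\subsection{The density theorem}
\begin{lem}\label{lem:size}
If $n\ge3$, then $C_\cF\le c_0^{\,n-1}$.
\end{lem}

\begin{proof}
The claim is local. It suffices to show that, for every $i$,
\[
2(n-1)k_i\ \ge\ \cc(\rho^\eta\otimes\rho^{\eta\vee})=\sw(\rho\otimes\rho^\vee)+n^2-\sum_lt_le_l^{2-\eta}.
\]

By Lemma~\ref{lem:BH}, $\sw(\rho\otimes\rho^\vee)=\int_0^\infty\big(n^2-\sum_B\rho(B)^2/d_B\big)dx$. Here $B$ runs over the balls of radius $x$ that meet $\rho$, and $d_B$ is the common value of $d_\sigma(x)$ on $B$. Each such ball has $\rho(B)^2/d_B\ge\rho(B)$. For the ball about $\rho_i$, with $u=u_\rho(x)$, the excess is $\rho(B)(u-1)\ge u(u-1)$. So the integrand is at most
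\[
n(n-1)-u(u-1)=(n-u)(n+u-1)\le2(n-1)(n-u).
\]
By \eqref{eq:sw}, $\sw(\rho\otimes\rho^\vee)\le2(n-1)\sw(\rho_i\otimes\rho^\vee)/n_i$.

With $e=e_i$, it remains to show that
\[
2(n-1)\big(n-1-\theta_i(e-1)\big)\ge n^2-\sum_lt_le_l^{2-\eta}.
\]
\begin{itemize}
\item If $\eta=1$, then $\theta_i=0$ and $2(n-1)^2\ge n^2-1$.
\item If $\eta=0$ and $\theta_i\le\frac12$, then $n_i\ge2$, so $e\le n-2$. The left side is at least $(n-1)(2n-1-e)\ge n^2-1$.
\item If $\eta=0$ and $\theta_i=1$, the left side is $2(n-1)(n-e)$. This is at least $n^2-e^2$ unless $e=n-1$. In that case $\rho$ has another constituent, so the right side is at most $n^2-e^2-1=2(n-1)$.\qedhere
\end{itemize}
\end{proof}

Let $\xi_1,\dots,\xi_n$ be the Satake parameters of $\pi_\ell$, with $|\xi_1|$ largest. Let $r$ be the largest integer with $\ell^r\le c_0$. Multiplying the local Euler factor by $\prod_{a\ge2}(1-\xi_aX)$ gives
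\[
\xi_1^r=\sum_{b=0}^{\min(r,n-1)}(-1)^b s_b(\xi_2,\dots,\xi_n)\,\lambda_\pi(\ell^{r-b}),
\]
where $s_b$ is the $b$-th elementary symmetric polynomial. Since $|\xi_a|\le\ell^{1/2}$, it follows that
\[
c_0^{2\sigma_\pi(\ell)}\ll_{n,\ell}\sum_b|\lambda_\pi(\ell^{r-b})|^2 .
\]
The large sieve inequality, applied to each $\ell^{r-b}$, now gives
\[
\sum_{\pi\in\cF(T)}w_\pi\,c_0^{2\sigma_\pi(\ell)}\ll C_\cF .
\]

Finally, $w_\pi L(1,\pi,\Ad)=\prod_{p\in S}h_p^{\eta_p}(\pi_p)L(1,\pi_p\times\tilde\pi_p)$. The factor at $p$ is $1$ if $\eta_p=0$, and at least $2^{-n-n^2}$ if $\eta_p=1$. Also $L(1,\pi,\Ad)\ll N^\epsilon$ by \cite{Li}. Hence $w_\pi\gg N^{-\epsilon}$ on $\cF(T)$. Together with Lemma~\ref{lem:size}, this completes the proof of Theorem~\ref{thm:app}.\qed

\begin{thebibliography}{99}
\bibitem{Ar} J. Arthur, \emph{A trace formula for reductive groups I}, Duke Math. J. 45 (1978).
\bibitem{As} E. Assing, \emph{A density theorem for Borel-type congruence subgroups and arithmetic applications}, arXiv:2303.08925.
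\bibitem{AB} E. Assing, V. Blomer, \emph{The density conjecture for principal congruence subgroups}, arXiv:2204.08868.
\bibitem{ABN} E. Assing, V. Blomer, P. Nelson, \emph{Local analysis of the Kuznetsov formula and the density conjecture}, arXiv:2404.05561.
\bibitem{AP} A.-M. Aubert, R. Plymen, \emph{Plancherel measure for $\GL(n,F)$ and $\GL(m,D)$: explicit formulas and Bernstein decomposition}, J. Number Theory 112 (2005).
\bibitem{Ba} E. M. Baruch, \emph{Bessel functions for $\GL(n)$ over a $p$-adic field}, in: Automorphic representations, $L$-functions and applications, de Gruyter, 2005.
\bibitem{Be} J. Bernstein, \emph{$P$-invariant distributions on $\GL(N)$ and the classification of unitary representations of $\GL(N)$}, Lecture Notes in Math. 1041, 1984.
\bibitem{BP} R. Beuzart-Plessis, \emph{Plancherel formula for $\GL_n(F)\backslash\GL_n(E)$ and applications to the Ichino--Ikeda and formal degree conjectures for unitary groups}, Invent. Math. 225 (2021).
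\bibitem{Bl} V. Blomer, \emph{Density theorems for $\GL(n)$}, Invent. Math. 232 (2023).
\bibitem{BH} C. Bushnell, G. Henniart, \emph{Higher ramification and the local Langlands correspondence}, Ann. of Math. 185 (2017).
\bibitem{BK} C. Bushnell, P. Kutzko, \emph{The admissible dual of $\GL(N)$ via compact open subgroups}, Princeton, 1993.
\bibitem{Ch} J. Chai, \emph{A weak kernel formula for Bessel functions}, arXiv:1512.02365.
\bibitem{DS1} M. Di Scipio, \emph{The weight two and opposite sign cases for the Fourier relative trace formulas}, arXiv:2603.13062.
\bibitem{DS2} M. Di Scipio, \emph{Non-archimedean generalisations of the Kuznetsov formulas}, arXiv:2611.34689.
\bibitem{GK} I. Gelfand, D. Kazhdan, \emph{Representations of the group $\GL(n,K)$ where $K$ is a local field}, in: Lie groups and their representations, 1975.
\bibitem{HO} G. Heckman, E. Opdam, \emph{Harmonic analysis for affine Hecke algebras}, Current Developments in Mathematics, 1996.
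\bibitem{HII} K. Hiraga, A. Ichino, T. Ikeda, \emph{Formal degrees and adjoint $\gamma$-factors}, J. Amer. Math. Soc. 21 (2008).
\bibitem{Hu} Y. Hu, \emph{The Petersson/Kuznetsov trace formula with prescribed local ramifications}, arXiv:2005.09949.
\bibitem{HPY} Y. Hu, I. Petrow, M. Young, \emph{A generalized $\PGL(2)$ Petersson/Bruggeman--Kuznetsov formula for analytic applications}, arXiv:2411.05672.
\bibitem{JPSS0} H. Jacquet, I. Piatetski-Shapiro, J. Shalika, \emph{Conducteur des repr\'esentations du groupe lin\'eaire}, Math. Ann. 256 (1981); correction by H. Jacquet, Pacific J. Math. 260 (2012).
\bibitem{JPSS} H. Jacquet, I. Piatetski-Shapiro, J. Shalika, \emph{Rankin--Selberg convolutions}, Amer. J. Math. 105 (1983).
\bibitem{JS} H. Jacquet, J. Shalika, \emph{On Euler products and the classification of automorphic representations I}, Amer. J. Math. 103 (1981).
\bibitem{Ja} S. Jana, \emph{Applications of analytic newvectors for $\GL(n)$}, arXiv:2001.09640.
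\bibitem{KL} A. Knightly, C. Li, \emph{A relative trace formula proof of the Petersson trace formula}, Acta Arith. 122 (2006).
\bibitem{LM} E. Lapid, Z. Mao, \emph{A conjecture on Whittaker--Fourier coefficients of cusp forms}, J. Number Theory 146 (2015).
\bibitem{Li} X. Li, \emph{Upper bounds on $L$-functions at the edge of the critical strip}, Int. Math. Res. Not. (2010).
\bibitem{LRS} W. Luo, Z. Rudnick, P. Sarnak, \emph{On the generalized Ramanujan conjecture for $\GL(n)$}, Proc. Sympos. Pure Math. 66, 1999.
\bibitem{PS} V. Pa\v sk\=unas, S. Stevens, \emph{On the realization of maximal simple types and epsilon factors of pairs}, Amer. J. Math. 130 (2008).
\bibitem{SV} Y. Sakellaridis, A. Venkatesh, \emph{Periods and harmonic analysis on spherical varieties}, Ast\'erisque 396 (2017).
\bibitem{St} E. Stade, \emph{Archimedean $L$-factors on $\GL(n)\times\GL(n)$ and generalized Barnes integrals}, Israel J. Math. 127 (2002).
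\bibitem{Ze} E. Zelingher, \emph{On values of the Bessel function for generic representations of finite general linear groups}, arXiv:2211.03678.
\end{thebibliography}
\end{document}
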